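\documentclass{amsart}
\usepackage{amssymb}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\e}{\epsilon}
\newcommand{\de}{\delta}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Rn}{\mathbb R^n}
\newcommand{\jx}{\langle x\rangle}
\newcommand{\jxi}{\langle \xi\rangle}
\newcommand{\cS}{\mathcal S}
\newcommand{\cA}{\mathcal A}
\newcommand{\cR}{\mathcal R}
\newcommand{\cH}{\mathcal H}
\newcommand{\cP}{\mathcal P}
\newcommand{\cL}{\mathcal L}
\newcommand{\cD}{\mathcal D}
\newcommand{\cO}{\mathcal O}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[Hardy's Uncertainty Principle with non-decaying potentials]{Hardy's Uncertainty Principle for Schr\"odinger evolutions with non-decaying potentials}
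\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the sharp Hardy uncertainty principle for Schr\"odinger equations with bounded complex potentials $V_0+V_1+V_2$, where $V_0=o(1)$, $\nabla V_1=o(|x|)$ and $\partial_tV_2=o(|x|^2)$ at infinity. None of these conditions can be relaxed from $o$ to $O$: the principle is false for general bounded potentials, even real ones, since a nonzero solution can have compact support at two times. It holds for every bounded potential if the solution has one finite moment of high enough order, and we find the optimal growth of that order with the size of the potential.
\end{abstract}
\maketitle

\section{Introduction}

This paper is concerned with unique continuation from two times for the Schr\"odinger evolutions
\begin{equation}\label{eq}
\partial_tu=i\left(\triangle u+V(x,t)u\right),\ \text{in}\ \Rn\times[0,T],
\end{equation}
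where $V$ is bounded and complex-valued. The aim is to decide which further conditions on $V$ are needed to conclude that a solution in $C([0,T],L^2(\Rn))$ with
\begin{equation}\label{decay}
\|e^{|x|^2/\beta^2}u(0)\|_{L^2(\Rn)}+\|e^{|x|^2/\alpha^2}u(T)\|_{L^2(\Rn)}<+\infty
\end{equation}
must vanish. Here $\alpha$ and $\beta$ are positive.

The model is Hardy's theorem on a function and its Fourier transform \cite{Ha}. Its $L^2$ version \cite{CP} is equivalent to the following statement:

\smallskip
\emph{If $V\equiv0$, \eqref{decay} holds and $T/\alpha\beta\ge1/4$, then $u\equiv0$.}
\smallskip

Building on \cite{KPV,EKPV06,EKPV08}, Escauriaza, Kenig, Ponce and Vega \cite[Theorem 1]{EKPV10} reached the same threshold for two classes of potentials:

\smallskip
\emph{If \eqref{decay} holds with $T/\alpha\beta>1/4$, then $u\equiv0$, provided that $V$ is bounded and either is a real time-independent potential plus a term with a prescribed Gaussian decay, or satisfies}
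\begin{equation}\label{old}
\lim_{R\to+\infty}\int_0^T\|V(t)\|_{L^\infty(\Rn\setminus B_R)}\,dt=0.
\end{equation}

They also showed that uniqueness fails at $T/\alpha\beta=1/4$ for a complex potential. Cassano and Fanelli \cite{CF} obtained the electromagnetic counterparts, and Fu and Sun \cite{FS} recently found an end-point example with a real, compactly supported potential. See \cite{EKPV12,FM} for surveys and \cite{Je,FSWZZ} for other principal parts. The conditions on $V$ serve to carry the decay from the times $0$ and $T$ to the times in between. The estimate of \cite{KPV} used for this purpose allows the limit in \eqref{old} to be small instead of zero, but all the results for \eqref{eq} and \eqref{decay} that we know of require the time-dependent part of $V$ to be small at infinity.

We show that this part may be large, as long as it does not oscillate too fast, and that some condition is nevertheless necessary. For a bounded $V$ set
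\[
\omega(V)=\inf\left(\int_0^T\Big\||V_0(t)|+\frac{|\nabla V_1(t)|}{|x|}+\frac{|\partial_tV_2(t)|}{|x|^2}\Big\|^2_{L^\infty(\Rn\setminus B_R)}dt\right)^{\frac12}.
\]
The infimum is taken over all $R\ge1$ and all decompositions $V=V_0+V_1+V_2$ into bounded complex-valued functions, and derivatives are distributional.

\begin{theorem}\label{T1}
There is $\e_0=\e_0(n,T,M)>0$ with the following property. Let $u$ in $C([0,T],L^2(\Rn))$ solve \eqref{eq}, with $\|V\|_\infty\le M$ and $\omega(V)<\e_0$. If \eqref{decay} holds and $T/\alpha\beta>1/4$, then $u\equiv0$.
\end{theorem}

The functional $\omega$ is subadditive, and it vanishes on every bounded complex potential which
\begin{enumerate}
\item[(a)] satisfies \eqref{old}, or
\item[(b)] is uniformly continuous in $x$ for almost every $t$, or
\item[(c)] is continuous, or just strongly measurable, as a map from $[0,T]$ to $L^\infty(\Rn)$.
\end{enumerate}
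In case (a) take $V_0=V$. In cases (b) and (c) take as $V_1$, respectively $V_2$, a mollification of $V$ in $x$, respectively in $t$, and as $V_0$ the remainder. Thus Theorem \ref{T1} applies to all sums of such potentials, whatever their size. In particular, it contains both cases of \cite[Theorem 1]{EKPV10}.

One would like to remove the condition on $\omega(V)$ altogether. The next result shows that this is impossible, no matter how large $T/\alpha\beta$ is. We write $\jx=(1+|x|^2)^{1/2}$ and
\[
M_\infty(V)=\lim_{R\to+\infty}\|V\|_{L^\infty((\Rn\setminus B_R)\times[0,T])}.
\]

\begin{theorem}\label{T2}
Let $n\ge1$, $T>0$ and let $p\ge1$ be an integer. There are a real-valued $V$ in $C^p(\Rn\times[0,T])$, with
\begin{equation}\label{Vbounds}
|V|\lesssim1,\qquad|\nabla V|\lesssim\jx,\qquad|\partial_tV|\lesssim\jx^2,
\end{equation}
and a nonzero solution $u$ of \eqref{eq} in $C([0,T],H^p(\Rn))$, such that $u(0)$ and $u(T)$ have compact support. Moreover, $\jx^pu$ is in $L^\infty([0,T],L^2(\Rn))$ and $TM_\infty(V)\le C\sqrt p$, with $C$ an absolute constant.
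\end{theorem}

By \eqref{Vbounds}, this potential can play the role of any one of $V_0$, $V_1$, $V_2$. Hence the three powers of $|x|$ in the definition of $\omega$ are optimal, and smallness cannot be dropped from any of the three terms.

The proof of Theorem \ref{T1} passes through the following result, which is valid for all bounded potentials.

\begin{theorem}\label{T3}
Let $u$ in $C([0,T],L^2(\Rn))$ solve \eqref{eq} with $V$ bounded, and let
\begin{equation}\label{threshold}
p>\frac12+\frac{T^2M_\infty(V)^2}{2\pi^2}\,.
\end{equation}
Assume that $\jx^pu$ is in $L^2(\Rn\times[0,T])$, or that $p$ is an integer and $u$ is in $L^2([0,T],H^p(\Rn))$. If \eqref{decay} holds and $T/\alpha\beta>1/4$, then $u\equiv0$.
\end{theorem}

The last assertion of Theorem \ref{T2} shows that the quadratic growth in \eqref{threshold} is optimal, both for moments and for derivatives.

Applying Theorem \ref{T3} to $u=u_1-u_2$, with $V=(F(u_1)-F(u_2))/u$ where $u\neq0$ and $V=0$ elsewhere, we obtain a non-linear result. Unlike \cite[Theorem 4]{EKPV10}, it does not ask the solutions to decay, so it covers constant or periodic backgrounds.

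\begin{theorem}\label{T4}
Let $F:\C\to\C$ have Lipschitz constant $M$ on a set containing the ranges of two solutions $u_1$, $u_2$ of $\partial_tu=i(\triangle u+F(u))$ in $\Rn\times[0,T]$. Assume that $u_1-u_2$ is in $C([0,T],H^p(\Rn))$ for an integer $p>\frac12+\frac{T^2M^2}{2\pi^2}$ and satisfies \eqref{decay} with $T/\alpha\beta>1/4$. Then $u_1\equiv u_2$.
\end{theorem}

The following picture motivates the proofs. A wave which leaves the origin at time $0$ and reaches $|x|\sim L$ has frequency of order $L$. A bounded potential oscillating at that frequency can reflect it, so that it is back at time $T$. If this happens at all scales $L$, the solution has a polynomial tail at intermediate times and none at the end points. Theorem \ref{T2} realizes this with an exact formula. As in Meshkov's construction \cite{Me}, the solution passes from one mode to another. Here the passage is made by the classical binary Darboux transformation \cite{MS,BPPP}.

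Theorem \ref{T3} says that such a tail cannot decay too fast. If $h$ is convex and slowly varying, then $\|h^pu(t)\|_{L^2}^{1/p}$ is comparable to a function $y$ satisfying, up to small errors,
\[
\ddot y\ge-\frac{\|V\|_\infty^2}{2p-1}\,y.
\]
For large $p$ this inequality has a maximum principle on $[0,T]$. An exponential is an increasing limit of convex functions of linear growth, so one finite moment gives exponential, and then Gaussian, decay at all times. From that point on we use the iteration of \cite{EKPV10}, to which the constant $1/4$ is due.

For Theorem \ref{T1} we must produce that moment. The weight $\jx^p$ cannot be truncated without destroying convexity. We truncate the solution instead, by applying a power of the resolvent of a harmonic oscillator which contains $V_2(t)$. The commutators that arise are controlled by $\omega(V)$. The high frequencies lost in this process are recovered from an estimate of local smoothing type, valid for every bounded potential.

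\section{A few Lemmas}

We denote by $(\cdot,\cdot)$ and $\|\cdot\|$ the inner product and norm of $L^2(\Rn)$, and also use $\|\cdot\|$ for the operator norm. The first lemma uses the frequency function, as in \cite{AN} and \cite[Lemma 2]{EKPV08}, but it allows a negative commutator.

\begin{lemma}\label{L1}
Let $p>\frac12+\frac{T^2M^2}{2\pi^2}$. There are $\eta>0$ and $C$, depending only on $p$, $M$ and $T$, for which the following holds. Let $\varphi:\Rn\to\R$ be smooth, with bounded derivatives of all positive orders. Assume that $e^{\varphi/p}$ is convex and
\begin{equation}\label{Ephi}
E_\varphi:=\triangle^2\varphi-4D^2\varphi\nabla\varphi\cdot\nabla\varphi+\tfrac1p\left((\triangle\varphi)^2+2\nabla\varphi\cdot\nabla\triangle\varphi\right)\le\eta.
\end{equation}
Let $v$ be in $C([0,T],L^2(\Rn))$, with $e^\varphi v$ in $L^2(\Rn\times[0,T])$ and
\[
\|e^\varphi(\partial_t-i\triangle)v(t)\|\le M\|e^\varphi v(t)\|+\gamma(t),\ \text{a.e. in}\ [0,T],
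\]
for some $\gamma\ge0$ in $L^2(0,T)$. Then
\[
\sup_{[0,T]}\|e^\varphi v(t)\|\le C\left(\|e^\varphi v(0)\|+\|e^\varphi v(T)\|+\|\gamma\|_{L^2(0,T)}\right).
\]
\end{lemma}

\begin{proof}
We may assume that the right-hand side is finite. As $\varphi$ is Lipschitz, convolution in $x$ with compactly supported mollifiers converges strongly to the identity in $L^2(e^{2\varphi}dx)$. It commutes with $\partial_t-i\triangle$, so the mollified functions satisfy the hypotheses with functions $\gamma$ that converge in $L^2(0,T)$ to the original one. By Fatou's lemma, we may therefore assume that $f=e^\varphi v$ is in $H^1([0,T],H^j(\Rn))$ for all $j$.

We have $\partial_tf=\cS f+\cA f+G$, where $\|G\|\le M\|f\|+\gamma$ and
\begin{equation}\label{SA}
\cS=-i\left(2\nabla\varphi\cdot\nabla+\triangle\varphi\right),\qquad\cA=i\left(\triangle+|\nabla\varphi|^2\right)
\end{equation}
are symmetric and skew-symmetric, respectively. Integration by parts gives
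\begin{align*}
([\cS,\cA]f,f)&=\int4D^2\varphi\nabla f\cdot\nabla\overline f+\left(4D^2\varphi\nabla\varphi\cdot\nabla\varphi-\triangle^2\varphi\right)|f|^2\,dx,\\
\|\cS f\|^2&=\int4|\nabla\varphi\cdot\nabla f|^2-\left((\triangle\varphi)^2+2\nabla\varphi\cdot\nabla\triangle\varphi\right)|f|^2\,dx.
\end{align*}
The convexity of $e^{\varphi/p}$ means that $D^2\varphi\ge-\frac1p\nabla\varphi\otimes\nabla\varphi$. Hence
\[
([\cS,\cA]f,f)\ge-\tfrac1p\|\cS f\|^2-\eta\|f\|^2.
\]

Let $K>\max\{\|f(0)\|,\|f(T)\|,\eta^{-1}\|\gamma\|_{L^2}\}$ and let $(a,b)$ be a component of the set where $\|f(t)\|>K$. Then $\|f(a)\|=\|f(b)\|=K$. On $[a,b]$ set
\[
H=\|f\|^2,\qquad N=(\cS f,f)/H,\qquad Y=\|(\cS-N)f\|.
\]
We have $\dot H=2NH+2\re(G,f)$ and $\|\cS f\|^2=Y^2+N^2H$, and
\begin{align*}
H\dot N&=2Y^2+([\cS,\cA]f,f)+2\re((\cS-N)f,G)\\
&\ge(2-\tfrac1p)Y^2-2Y\|G\|-\tfrac1pN^2H-\eta H
\ge-\tfrac p{2p-1}\|G\|^2-\tfrac1pN^2H-\eta H.
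\end{align*}
Therefore $y(t)=\exp(\frac1p\int_a^tN)$ satisfies $\ddot y\ge-qy$, with
\[
q=\frac{(M+\gamma/K)^2}{2p-1}+\frac\eta p=\frac{M^2}{2p-1}+q_1,\qquad\|q_1\|_{L^1}\le C\eta,
\]
if $\eta\le1$. The derivative of $\log(\|f\|/y^p)$ is bounded in absolute value by $M+\gamma/K$, so
\begin{equation}\label{compare}
C^{-1}Ky^p\le\|f\|\le CKy^p,\ \text{in}\ [a,b].
\end{equation}
In particular, $m=\max\{y(a),y(b)\}\le C$. Test the inequality for $y$ against $z=(y-m)_+$. Poincar\'e's inequality and $\|z\|_\infty\le\sqrt T\|\dot z\|_{L^2}$ give
\[
\|\dot z\|_{L^2}^2\le\int_a^bq(z^2+mz)\,dt\le\left(\frac{M^2T^2}{(2p-1)\pi^2}+T\|q_1\|_{L^1}\right)\|\dot z\|_{L^2}^2+C\|\dot z\|_{L^2}.
\]
The parenthesis is less than $1$ when $\eta$ is small. Thus $y\le C$, and $\|f\|\le CK$ by \eqref{compare}.
\end{proof}

The scheme of the next proof, which truncates linear weights and then averages them, comes from \cite{KPV} and \cite{EKPV08}. Our truncated weights are convex and unbounded.

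\begin{lemma}\label{L2}
Let $u$ in $C([0,T],L^2(\Rn))$ solve \eqref{eq} with $V$ bounded, and let $\jx^pu$ be in $L^2(\Rn\times[0,T])$ for some $p$ satisfying \eqref{threshold}. If $\mu>0$ and $e^{\mu|x|^2}u(t)$ is in $L^2(\Rn)$ for $t=0$ and $t=T$, then $\sup_{[0,T]}\|e^{\mu|x|^2}u(t)\|<+\infty$.
\end{lemma}

\begin{proof}
Choose $M$ and $R$ such that $|V|\le M$ for $|x|\ge R$ and Lemma \ref{L1} applies to $p$ and $M$. For $\lambda,L>0$ and $0<\e\le1$, set
\[
g(s)=\frac1\lambda+\frac1{p\e}\log\left(1+e^{\e(s-L)}\right),\qquad\varphi(s)=\lambda s-\int_{-\infty}^s\Big(\lambda-\frac1g\Big).
\]
Then $\varphi'=1/g$ and $0\le g'\le1/p$, so $e^{\varphi/p}$ is convex. Since $g(s)\ge\frac1\lambda+\frac1p(s-L)_+$, the function $e^{\varphi(s)}\langle s\rangle^{-p}$ is bounded. Also, $\varphi(s)$ increases to $\lambda s$ as $L\to+\infty$.

Each derivative of $\log(1+e^z)$ is bounded by a multiple of $e^z/(1+e^z)\le\log(1+e^z)$. Thus $|g^{(j)}|\le C_j\e^jg$ and $|\varphi^{(j+1)}|\le C_j\e^j\lambda$. It follows that $\varphi(x_1)$ satisfies \eqref{Ephi} for all $L$, once $\e$ is small. Apply Lemma \ref{L1} with $\gamma(t)=e^{\lambda R}\|Vu(t)\|_{L^2(B_R)}$ and let $L\to+\infty$. After a rotation we find that
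\[
\|e^{\lambda\cdot x}u(t)\|^2\le C\left(\|e^{\lambda\cdot x}u(0)\|^2+\|e^{\lambda\cdot x}u(T)\|^2+e^{2|\lambda|R}\|Vu\|^2_{L^2(B_R\times[0,T])}\right)
\]
for all $t$ and all $\lambda\in\Rn\setminus\{0\}$, with $C$ independent of $\lambda$. To finish, integrate against $e^{-|\lambda|^2/2\mu}d\lambda$ and use $\int e^{2\lambda\cdot x-|\lambda|^2/2\mu}d\lambda=(2\pi\mu)^{n/2}e^{2\mu|x|^2}$.
\end{proof}

We quote the following result of Escauriaza, Kenig, Ponce and Vega. It is what the induction in \cite[\S3]{EKPV10}, based on \cite[Lemma 4]{EKPV10}, proves. The structural conditions on $V$ are used there only before the induction starts, to obtain the bound that is assumed here.

\begin{lemma}\label{L3}
Let $u$ in $C([-1,1],L^2(\Rn))$ solve $\partial_tu=i(\triangle u+Vu)$ with $V$ bounded and complex-valued. If $\sup_{[-1,1]}\|e^{\mu|x|^2}u(t)\|<+\infty$ for some $\mu>1/8$, then $u\equiv0$.
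\end{lemma}

We also need some standard facts on the Weyl quantization $\Op$. For $\ell\ge1$, let $\Sigma^m_\ell$ be the class of symbols with
\[
|\nabla_x^j\nabla_\xi^la(x,\xi)|\le C_{jl}(\ell+|\xi|)^{m-l},\qquad j,l\ge0.
\]
The following statements hold with constants that depend on the $C_{jl}$ but not on $\ell$. See \cite[Theorems 18.5.4, 18.6.3 and 18.6.7]{Ho}, with the metric $|dx|^2+|d\xi|^2/(\ell^2+|\xi|^2)$.
\begin{enumerate}
\item[(W1)] If $a,b\in\Sigma^0_\ell$ and $s\in\Sigma^1_\ell$, then $\|\Op(a)\|\le C$, and the operators $\Op(a)\Op(b)-\Op(ab)$ and $\Op(a)\Op(s)+\Op(s)\Op(a)-2\Op(as)$ have norm at most $C/\ell$.
\item[(W2)] If $m\in\{0,1\}$ and $0\le a\in\Sigma^m_\ell$, then $\Op(a)\ge-C\ell^{m-1}$.
\end{enumerate}

Given an integer $k\ge1$, $0<\de\le1$ and $L\ge1$, we set
\begin{equation}\label{defs}
r=\left(L^2+\de^2\jx^2\right)^{\frac12},\qquad w=\Big(\frac{L\jx}r\Big)^{2k},\qquad\sigma=\frac{r^2}{r^2+|\xi|^2}\,.
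\end{equation}
The weight $w$ is bounded, $w\ge2^{-k}$, and $w$ increases to $\jx^{2k}$ as $L\to+\infty$. A smooth function of $(x,\xi,\sqrt{L^2+\de^2})\ne0$ which is homogeneous of degree at most zero lies in $\Sigma^0_L$, uniformly in $L$. This is the case for $\sigma$.

The next lemma says that the frequencies $|\xi|\lesssim r$ control $wu$. The proof uses escape functions, as is usual for local smoothing estimates \cite{Do}.

\begin{lemma}\label{L4}
Let $u$ in $C([0,T],L^2(\Rn))$ solve \eqref{eq} with $\|V\|_\infty\le M$, and let $f=wu$. There is $C=C(n,T,M,k,\de)$ such that, for all large $L$,
\[
\sup_{[0,T]}\|f(t)\|\le C\Big(\|f(0)\|+\|f(T)\|+\sup_{[0,T]}\|\Op(\sigma)^kf(t)\|\Big).
\]
\end{lemma}

\begin{proof}
Let $\varphi=\log w$. Then $\nabla\varphi=\vartheta x/\jx^2$, with $\vartheta=2kL^2/r^2\in(0,2k]$. Thus $|\nabla\varphi|\le k$, and all derivatives of $\vartheta$ and $\nabla\varphi$ are bounded uniformly in $L$. By \eqref{SA},
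\[
\partial_tf=i\triangle f+\Op(2\xi\cdot\nabla\varphi)f+G,\qquad\|G\|\le(M+k^2)\|f\|.
\]
For a real symbol $a\in\Sigma^0_\ell$ put $\mathcal Xa=2\xi\cdot\nabla_xa+4a\,\xi\cdot\nabla\varphi$. Since $i[\Op(a),\triangle]=\Op(2\xi\cdot\nabla_xa)$, (W1) gives
\begin{equation}\label{Heis}
\partial_t(\Op(a)f,f)\ge(\Op(\mathcal Xa)f,f)-C\ell^{-1}\|f\|^2-2\|\Op(a)\|\|f\|\|G\|.
\end{equation}
We use \eqref{Heis} only after bounding $\Op(\mathcal Xa)$ from below by a bounded operator and integrating in time. In that form it is justified by approximating $u(0)$ and $Vu$ by Schwartz functions in Duhamel's formula.

First take $\ell=1$ and $a=\chi(c)$, where
\[
c=\frac{x\cdot\xi}{\jx\jxi}\,,\qquad\chi(c)=\frac{(1+c)^{4k}}{(1+c)^{4k}+(1-c)^{4k}}\,.
\]
We have $(1-c^2)\chi'=8k\chi(1-\chi)$ and
\[
\xi\cdot\nabla_xc=\frac{\jxi}{\jx}(1-c^2)-\frac1{\jx\jxi}\,,\qquad\xi\cdot\nabla\varphi=\frac{\jxi}{\jx}\,\vartheta c.
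\]
Hence, modulo $\Sigma^0_1$,
\[
\mathcal Xa\equiv\frac{4\jxi}{\jx}\,a\left(4k(1-a)+\vartheta c\right),\qquad\mathcal X(a-1)\equiv\frac{4\jxi}{\jx}(1-a)\left(4ka-\vartheta c\right).
\]
Both expressions are non-negative, because $a-\frac12$ has the sign of $c$. By (W2) and \eqref{Heis}, the functions $Q_1=(\Op(a)f,f)$ and $Q_2=(\Op(a-1)f,f)$ satisfy $\dot Q_j\ge-C\|f\|^2$. We compare $Q_1(t)$ with $Q_1(T)$ and $Q_2(t)$ with $Q_2(0)$. As $\|f\|^2=Q_1-Q_2$, this gives
\begin{equation}\label{sup}
\sup_{[0,T]}\|f(t)\|^2\le C\Big(\|f(0)\|^2+\|f(T)\|^2+\int_0^T\|f\|^2\,dt\Big).
\end{equation}

Next take $\ell=L$, $K=4(M+k^2)/\de$ and
\[
b=\frac{x\cdot\xi}{|\xi|^2+K^2r^2}\,.
\]
By homogeneity, $b$, $\xi\cdot\nabla_xb$ and $\xi_j\xi_l/(|\xi|^2+K^2r^2)$ lie in $\Sigma^0_L$. Hence so does $\mathcal Xb$. Moreover, $b\,\xi\cdot\nabla\varphi\ge0$ and
\[
\xi\cdot\nabla_xb=\frac{|\xi|^2}{|\xi|^2+K^2r^2}-\frac{2K^2\de^2(x\cdot\xi)^2}{(|\xi|^2+K^2r^2)^2}\ge1-3K^2\sigma.
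\]
Thus $\mathcal Xb\ge\frac32-C\sigma^{2k}$. Since $|b|\le1/(2K\de)$, (W2) gives $\|\Op(b)\|\le1/(2K\de)+C/L$. From \eqref{Heis}, (W1) and (W2),
\[
\partial_t(\Op(b)f,f)\ge\left(\tfrac54-\tfrac CL\right)\|f\|^2-C\|\Op(\sigma)^kf\|^2.
\]
Integrate this inequality over $[0,T]$ and insert the result in \eqref{sup}.
\end{proof}

Now let $V_2$ be a bounded complex function on $\Rn$, and set
\[
\cH=r^2-\triangle-V_2,\qquad\cR=\cH^{-1},\qquad Z=[\triangle,r^2]=\de^2(4x\cdot\nabla+2n).
\]
Let $\cD=\{z\in H^2(\Rn):|x|^2z\in L^2(\Rn)\}$ be the domain of the harmonic oscillator. When $L^2\ge2\|V_2\|_\infty$, $\cH$ is an isomorphism from $\cD$ to $L^2$ and, by duality, from $L^2$ to $\cD^*$.

By a \emph{weight} we mean a positive multiple of $\jx^ar^b$, with $a,b\in\R$. We write $B=O(\theta r^{-j})$ if, for each weight $m$,
\[
\|mr^jBh\|\le C\theta\|mh\|,\qquad h\in L^2(\Rn),
\]
as soon as $L$ is large in terms of $a$, $b$ and $\|V_2\|_\infty$. Here $C$ depends only on $n$ and $k$. Such bounds multiply under composition. Only finitely many pairs $(a,b)$ will occur.

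\begin{lemma}\label{L5}
With this notation:
\begin{enumerate}
\item[(i)] $\cR=O(r^{-2})$, $\nabla\cR$ and $\cR\nabla$ are $O(r^{-1})$, and $Z\cR$ and $\cR Z$ are $O(\de)$.
\item[(ii)] $[Z,\cR]=O((1+\|V_2\|_\infty)r^{-2})$.
\item[(iii)] $\|wr^{2k}\cR^kw^{-1}-\Op(\sigma)^k\|\le C'/L$ for large $L$, with $C'=C'(n,k,\de,\|V_2\|_\infty)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\cH z=h+\nabla\cdot\mathbf h$, with $z$, $h$ and $\mathbf h$ in $L^2$. By the Lax--Milgram lemma, $rz$ and $\nabla z$ are in $L^2$. Test the equation against $m_j^2z$, where $m_j=\min\{m,j\}$. Since $|\nabla m_j|\le(|a|+|b|)m_j$ and $r\ge L$, the terms containing $V_2$ or $\nabla m_j$ can be absorbed for large $L$. Letting $j\to+\infty$, we get
\[
\|mrz\|+\|m\nabla z\|\le C\left(\|mr^{-1}h\|+\|m\mathbf h\|\right),
\]
with $C$ absolute. This and $\de|x|\le r$ give (i). For $\cR Z$, write $Zh=\de^2(4\nabla\cdot(xh)-2nh)$ and argue first with compactly supported $h$.

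Part (ii) follows from (i) and the identity
\[
[Z,\cR]=\cR[\cH,Z]\cR=\cR\left(-8\de^4|x|^2-8\de^2\triangle-V_2Z+ZV_2\right)\cR.
\]

The symbol of $r^2-\triangle$ is quadratic, so the composition formula is exact:
\[
\Op(\sigma)(r^2-\triangle)=r^2+\Op\left(\tfrac1{2i}\{\sigma,r^2+|\xi|^2\}-\tfrac14(\triangle_x+\de^2\triangle_\xi)\sigma\right).
\]
The last symbol is in $\Sigma^0_L$ by homogeneity. Thus $\|\Op(\sigma)\cH-r^2\|\le C'$, and so $\|\Op(\sigma)-r^2\cR\|\le C'L^{-2}$. If $m=wr^{2j}$, $0\le j<k$, and $z=\cR m^{-1}h$, then
\[
\cH(mz)=h-2\nabla m\cdot\nabla z-z\triangle m.
\]
By (i), the last two terms have norm at most $C\|h\|/L$. Hence $\|mr^2\cR m^{-1}-\Op(\sigma)\|\le C'/L$. The product of the operators $mr^2\cR m^{-1}$, for $j=k-1,\dots,0$, is $wr^{2k}\cR^kw^{-1}$, and (iii) follows.
\end{proof}

The last lemma is the binary Darboux transformation \cite{MS,BPPP}, with base point at $+\infty$. We include the short verification.

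\begin{lemma}\label{L6}
Let $\psi$ and the entries of the row vector $d=(d_1,\dots,d_J)$ be classical solutions of $\partial_tf=i\partial_x^2f$ in $\R\times[-1,1]$. Assume that they and their first two $x$-derivatives are $O(1/x)$ as $x\to+\infty$, uniformly in $t$. Set
\[
\Gamma=\int_x^{+\infty}d^*d\,dy,\qquad q=\int_x^{+\infty}d^*\psi\,dy,
\]
and assume that the matrix $\Gamma$ is everywhere invertible. Then
\begin{equation}\label{UW}
U=\psi-d\,\Gamma^{-1}q,\qquad W=-2\partial_x\left(d\,\Gamma^{-1}d^*\right)
\end{equation}
satisfy $\partial_tU=i(\partial_x^2U+WU)$, and $W$ is real-valued.
\end{lemma}

\begin{proof}
$W$ is real because $\Gamma$ is Hermitian. The equation gives
\begin{equation}\label{qder}
q_x=-d^*\psi,\qquad q_t=-i(d^*\psi_x-d_x^*\psi),
\end{equation}
and the same formulae hold for $\Gamma$, with $d$ in place of $\psi$. With $\cL=\partial_t-i\partial_x^2$, we get $\cL q=2id_x^*\psi$ and $\cL\Gamma=2id_x^*d$. Let $\phi=d\,\Gamma^{-1}$. Then
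\[
0=\cL(\phi\Gamma)=(\cL\phi)\Gamma+2i(\phi d_x^*+\phi_xd^*)d=(\cL\phi)\Gamma-iWd,
\]
so $\cL\phi=iW\phi$. In the same way, $\cL(\phi q)=(\cL\phi)q-iW\psi=-iWU$.
\end{proof}

\section{Proofs of Theorems \ref{T1}, \ref{T2} and \ref{T3}}

\begin{proof}[Proof of Theorem \ref{T3}]
We first check that the second assumption implies the first. Let $h=\min\{\jx,L\}$ and $a_j=\|h^{p-j}\nabla^ju(t)\|$, $0\le j\le p$. Integration by parts gives $a_j^2\le Ca_{j-1}(a_j+a_{j+1})$ for $0<j<p$. By induction, $a_j\le\e a_{j+1}+C_\e a_0$ for all $\e>0$, and so $a_1\le C(a_0+a_p)$. The equation yields
\[
\partial_ta_0^2\le C(a_0^2+a_0a_1)\le C\left(a_0^2+\|u(t)\|_{H^p}^2\right),
\]
with $C$ independent of $L$. By Gronwall's inequality, $\|\jx^pu(t)\|$ is bounded.

Lemma \ref{L2}, with $\mu=\min\{\alpha^{-2},\beta^{-2}\}$, now shows that $\|\jx^ju(t)\|$ is bounded on $[0,T]$ for every $j$. We apply the Appell transformation, as in \cite[\S3]{EKPV10}. With $D(t)=\alpha(1-t)+\beta(1+t)$ and $\lambda=\sqrt{2\alpha\beta T}/D$, set
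\[
\widetilde u(x,t)=\lambda^{\frac n2}\,u\left(\lambda x,\tfrac{\beta(1+t)T}{D}\right)e^{i(\beta-\alpha)|x|^2/4D},\qquad-1\le t\le1.
\]
This function solves the equation with the bounded potential $\lambda^2V(\lambda x,\beta(1+t)T/D)$, and all its moments are bounded. By \eqref{decay}, $e^{\mu|x|^2}\widetilde u(\pm1)$ is in $L^2(\Rn)$ for $\mu=T/2\alpha\beta>1/8$. A second application of Lemma \ref{L2}, with $p$ as large as needed, gives $\sup_{[-1,1]}\|e^{\mu|x|^2}\widetilde u(t)\|<+\infty$. By Lemma \ref{L3}, $\widetilde u\equiv0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
Fix an integer $k$ with $2k>\frac12+\frac{T^2(M+1)^2}{2\pi^2}$. By Theorem \ref{T3}, it is enough to show that $\|\jx^{2k}u(t)\|$ is bounded.

Let $\varphi=k\log(\Lambda^2+|x|^2)$. Then $e^{\varphi/2k}$ is convex and, by scaling, $|E_\varphi|\le C\Lambda^{-4}$. Fix $\Lambda\ge1$ so that Lemma \ref{L1} applies to $\varphi$, with $p=2k$ and with $M+1$ in place of $M$. Since $\jx^{2k}\le e^\varphi\le\Lambda^{2k}\jx^{2k}$, Lemma \ref{L5}(i) allows us to fix $\de$ so that
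\begin{equation}\label{delta}
k\|e^\varphi Z\cR h\|\le\|e^\varphi h\|
\end{equation}
for any bounded $V_2$, when $L$ is large. The numbers $k$, $\Lambda$, $\de$ and the constants $C$ below depend only on $n$, $T$ and $M$. The constants $C'$ may also depend on $u$, $V$ and its decomposition, but not on $L$.

Take a decomposition as in the definition of $\omega(V)<\e_0$. Multiply its terms by a cutoff $\zeta(x/R)$, where $0\le\zeta\le1$, $\zeta=0$ in $B_2$ and $\zeta=1$ outside $B_3$. This adds $O(R^{-2})$ to $|\nabla V_1|/|x|$. For large $R$ we obtain $V=V_c+V_0+V_1+V_2$, where all terms are bounded, $V_c$ has bounded support, and
\[
|V_0|+\jx^{-1}|\nabla V_1|+\jx^{-2}|\partial_tV_2|\le\kappa(t),\ \text{in}\ \Rn\times[0,T],\qquad\|\kappa\|_{L^2(0,T)}\le\e_0.
\]
After a change on a null set, $V_2$ is absolutely continuous in $t$. Define $\cH$ and $\cR$ with $V_2(t)$, and set
\[
f=wu,\qquad v=L^{2k}\cR^ku,\qquad X=\sup_{[0,T]}\|f(t)\|<+\infty.
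\]
Then $\jx^{2k}v=wr^{2k}\cR^kw^{-1}f$, and $\|\jx^{2k}v(t)\|\le C\|f(t)\|$ by Lemma \ref{L5}(i). By \eqref{decay}, $\|f(0)\|+\|f(T)\|\le C'$. Lemmas \ref{L4} and \ref{L5}(iii) give, for large $L$,
\begin{equation}\label{Xv}
X\le C'+C\sup_{[0,T]}\|\jx^{2k}v(t)\|.
\end{equation}

We now find the equation for $v$. Let
\[
\cP=\partial_t-i(\triangle+V_1+V_2)=\partial_t+i\cH-i(r^2+V_1),
\]
so that $\cP u=i(V_0+V_c)u$. If $z$ is in $C([0,T],L^2)$ and $\cP z$ is in $L^2([0,T],L^2)$, then the same is true of $\cR z$, and
\begin{equation}\label{comm}
\cP\cR z=\cR\cP z+\cR\left(\partial_tV_2+i[\triangle,V_1]+iZ\right)\cR z.
\end{equation}
Indeed, $z$ is in $H^1([0,T],\cD^*)$. By the resolvent identity, $\cR^*h$ is in $H^1([0,T],\cD)$ for each $h$ in $L^2$, and so $\partial_t(\cR z)=\cR\partial_tz+\cR(\partial_tV_2)\cR z$. Also, $[g,\cR]=-\cR[\triangle,g]\cR$ for $g=r^2+V_1$, as one sees by applying $\cH$ to $g\cR h\in L^2$.

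We have $[\triangle,V_1]z=\nabla\cdot(z\nabla V_1)+\nabla V_1\cdot\nabla z$, together with $|\nabla V_1|\le\kappa r/\de$ and $|\partial_tV_2|\le\kappa r^2/\de^2$. Lemma \ref{L5}(i) then shows that
\[
\cR\left(\partial_tV_2+i[\triangle,V_1]\right)\cR=O(\kappa\de^{-2}r^{-2}).
\]
By Lemma \ref{L5}(ii),
\[
\cR^jZ\cR^{k+1-j}=Z\cR^{k+1}+O(C'L^{-2}r^{-2k}),\qquad1\le j\le k.
\]
Moreover, $[\cR^k,V_0]=O(\kappa r^{-2k})$. Applying \eqref{comm} $k$ times, we arrive at
\[
(\partial_t-i\triangle)v=iVv+ikZ\cR v+iL^{2k}[\cR^k,V_c]u+L^{2k}Bu,
\]
where $B=O((\kappa\de^{-2}+C'L^{-2})r^{-2k})$. Using the weight $w$ and the bounded support of $V_c$, we get
\[
\|\jx^{2k}L^{2k}Bu\|\le(C\kappa+C'L^{-2})X,\qquad\|\jx^{2k}L^{2k}[\cR^k,V_c]u\|\le C'.
\]
Together with \eqref{delta}, this yields
\[
\|e^\varphi(\partial_t-i\triangle)v\|\le(M+1)\|e^\varphi v\|+(C\kappa+C'L^{-2})X+C'.
\]

Lemma \ref{L1} and \eqref{Xv} now give $X\le C'+(C\e_0+C'L^{-2})X$. Choose $\e_0=1/(2C)$. Then $X\le C'$ for all large $L$, and letting $L\to+\infty$ completes the proof.
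\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
By scaling and translation, we may work on the time interval $[-1,1]$. We first build a solution on the line which vanishes on a half-line at $t=\pm1$. Let $J\ge3$ be the least odd integer with $\nu:=J^2\ge2p+5$. For $0\le j\le J$, set $s_j=-\frac12+\frac jJ\ne0$ and
\[
\ell_j(t)=\tfrac34+s_j^2-2s_jt=\tfrac34-t^2+(t-s_j)^2.
\]
Then $\ell_0=1+t$, $\ell_J=1-t$, and the other $\ell_j$ are positive on $[-1,1]$. Let $t_j$ be the zero of $\ell_j$ and let $\tau_j=\dot\ell_j/\ell_j=1/(t-t_j)$. We have
\begin{equation}\label{tau}
\tau_j-\tau_l=\frac{2(s_l-s_j)(\frac34-s_js_l)}{\ell_j\ell_l}\,,
\end{equation}
which is bounded away from zero on $(-1,1)$ when $j\ne l$.

\smallskip
\emph{The free waves.} Let $\chi$ be smooth, with $\chi=1$ on $(-\infty,-1]$ and $\chi=0$ on $[-\frac12,+\infty)$. Consider the free waves
\[
\Phi(x,t)=-\int_x^{+\infty}e^{it\partial_x^2}\chi'\,dy,\qquad\Psi(\cdot,t)=e^{it\partial_x^2}\left((1-\chi)(-x)_+^{\nu-1}\right).
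\]
Both vanish for $x\ge0$ at $t=0$. The function $\Phi$ is smooth. It tends rapidly to $0$ as $x\to+\infty$ and to $1$ as $x\to-\infty$, with rapidly decreasing derivatives, uniformly for bounded $t$.

Say that a function is of class $\mathcal C^m$ if its derivatives $\partial_x^a\partial_t^b$ with $a+2b\le m$ are continuous. Since $\Psi(\cdot,0)$ is in $H^{\nu-1}(\R)$, $\Psi$ is of class $\mathcal C^{\nu-2}$. For $|x|\ge2$, the substitution $z=-y+y^2/2x$ in the integral formula for $\Psi$ gives
\[
\Psi(x,t)=(4\pi it)^{-\frac12}e^{ix^2/4t}\int_0^{+\infty}e^{ixz/2t}z^{\nu-1}h(z,1/x)\,dz,
\]
where $h$ is smooth and compactly supported on $[0,+\infty)\times[-\frac12,\frac12]$ and $h(0,\cdot)=1$. After $N$ integrations by parts, the integral becomes
\[
\sum_{l=\nu}^N\Big(\frac{2it}x\Big)^l\partial_z^{l-1}(z^{\nu-1}h)\big|_{z=0}+\Big(\frac{2it}x\Big)^N\int_0^{+\infty}e^{ixz/2t}\partial_z^N(z^{\nu-1}h)\,dz.
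\]
As $N$ is arbitrary, it equals $(t/x)^\nu A(t/x,1/x)$, with $A$ smooth and $A(0,0)\ne0$. The sign of $t-t_j$ is constant on $(-1,1)$. Hence there are constants $\gamma_j$ such that
\begin{equation}\label{asym}
\gamma_j\Psi(x,t-t_j)=x^{-\nu}\ell_j^{\nu-\frac12}e^{i\tau_jx^2/4}A_j(t,1/x),\qquad|x|\ge2,
\end{equation}
with $A_j$ smooth on $[-1,1]\times[-\frac12,\frac12]$ and $A_j(t,0)=1$. Define
\[
\psi_j(x,t)=\Phi(x,t-t_j)+\gamma_j\Psi(x,t-t_j).
\]
We shall apply Lemma \ref{L6} with $\psi=\psi_0$ and $d_j=\psi_j-\psi_0$.

\smallskip
\emph{The transformed solution.} Write $F=\cO_m(x^c)$ if $F$ is of class $\mathcal C^m$ in $\R\times[-1,1]$ and $|\partial_x^a\partial_t^bF|\lesssim x^{c+a+2b}$ for $x\ge2$ and $a+2b\le m$. In \eqref{asym}, the factor $\ell_j^{\nu-1/2}$ absorbs the negative powers of $\ell_j$ produced by such derivatives when $m=\nu-2$. Thus $\psi_j=\cO_{\nu-2}(x^{-\nu})$. By \eqref{qder}, $q$ and $\Gamma$ are $\cO_{\nu-2}(x^{1-2\nu})$.

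Let $\lambda_j=\ell_j^{2\nu-1}$. By \eqref{asym}, \eqref{tau} and an integration by parts, $\int_x^{+\infty}\overline{\psi_j}\psi_l\,dy=O(x^{-2\nu})$ for $j\ne l$. Therefore, uniformly in $t$,
\begin{equation}\label{Gram}
\Gamma=\frac{x^{1-2\nu}}{2\nu-1}\left(\Gamma_0+O(1/x)\right),\qquad\Gamma_0=\operatorname{diag}(\lambda_1,\dots,\lambda_J)+\lambda_0\mathbf 1^*\mathbf 1,
\end{equation}
where $\mathbf 1=(1,\dots,1)$. At each time at most one $\lambda_j$ vanishes, so $\Gamma_0$ is positive definite on all of $[-1,1]$. Since $\Gamma$ is non-increasing in $x$, it is invertible everywhere, $\Gamma^{-1}$ is bounded for $x\le2$, and $\Gamma^{-1}=\cO_{\nu-2}(x^{2\nu-1})$. Lemma \ref{L6} applies, and
\begin{equation}\label{sizes}
U=\cO_{\nu-2}(x^{-\nu}),\qquad d\,\Gamma^{-1}d^*=\cO_{\nu-2}(x^{-1}),\qquad W=\cO_{\nu-3}(1).
\end{equation}

Let $x\ge0$. At $t=-1$ we have $\psi_0=0$, so $q=0$ and $U=0$. At $t=1$ we have $\psi_J=0$, so $\psi=-d_J$ and $-q$ is the last column of $\Gamma$. Again $U=0$. Thus
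\begin{equation}\label{vanish}
U(x,\pm1)=0,\ \text{for}\ x\ge0.
\end{equation}
As $x\to-\infty$, $\psi_j=1+O(|x|^{-\nu})$. Hence $d=O(|x|^{-\nu})$, $q$ is bounded, and $U\to1$ uniformly in $t$.

\smallskip
\emph{The size of $W$ at infinity.} Let $|t|<1$. For $a\in\C^{J+1}$ write $a'=(a_j-a_0)_{j=1}^J$. Then
\[
a'\,\Gamma_0^{-1}(b')^*=\sum_{j=0}^J\frac{a_j\overline{b_j}}{\lambda_j}-\Big(\sum_{j=0}^J\frac1{\lambda_j}\Big)^{-1}\sum_{j,l=0}^J\frac{a_j\overline{b_l}}{\lambda_j\lambda_l}\,.
\]
Indeed, neither side changes when a constant is added to all the $a_j$ or to all the $b_j$. For $a_0=b_0=0$, this is the formula for the inverse of a rank-one perturbation.

By \eqref{UW}, $W=-4\re(d_x\Gamma^{-1}d^*)-2(d\,\Gamma^{-1}d^*)^2$. We use \eqref{asym}, \eqref{Gram} and the last identity, with the bounded vectors $b_j=\sqrt{\lambda_j}\,e^{i\tau_jx^2/4}$ and $a_j=\frac i2\tau_jb_j$. Uniformly in $t$, we get
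\[
W=-2(2\nu-1)\im\sum_{j,l}\tau_j\sqrt{\theta_j\theta_l}\,e^{i(\tau_j-\tau_l)x^2/4}+O(1/x),\qquad\theta_j=\frac{\lambda_j^{-1}}{\sum_l\lambda_l^{-1}}\,.
\]
Let $*$ denote an index that minimizes $\ell_j(t)$, so that $s_*$ is a point $s_j$ nearest to $t$. Let $k_j=J|s_j-s_*|$. Replacing the factor $\tau_j$ by $\tau_j-\tau_*$ does not change the imaginary part above. Using $\sqrt{\theta_j}\le(\ell_*/\ell_j)^{\nu-1/2}$ and \eqref{tau}, we obtain
\begin{equation}\label{Wsize}
|W|\le8J\Big(\sum_{j\ne*}\frac{k_j}{\ell_j^2}\,\rho_j\Big)\Big(\sum_l\rho_l\Big)+O(1/x),\qquad\rho_j=(\ell_*/\ell_j)^{\nu-\frac32}.
\end{equation}
We always have $\ell_*\le1-|t|$ and $\ell_j-\ell_*\ge k_j(k_j-1)/J^2$. Hence $\rho_j\le e^{-k_j(k_j-1)/2}$. This bounds the second sum by an absolute constant. It also bounds the first sum when $|t|\le\frac34$, since then $\ell_j\ge\frac3{16}$. When $|t|\ge\frac34$ and $j\ne*$, we have $\ell_j-\ell_*\ge1/(2J)$ and $\ell_*\le\frac14$. Then $\rho_j\le e^{-J}$, and the first sum is at most $4J^4e^{-J}$. Thus, with absolute constants,
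\begin{equation}\label{Wlim}
\limsup_{x\to+\infty}\,\sup_{[-1,1]}|W(x,t)|\le CJ\le C\sqrt p.
\end{equation}

\smallskip
\emph{A radial solution in $\Rn$.} It remains to remove the left half of the line. We keep the potential real by preserving the continuity equation, a standard device which is also used in \cite{FS}. After a translation in $x$, we may assume that $|U-1|\le\frac12$ for $x\le3$. There we write $U=|U|e^{i\Theta_0}$. Let $m_0=\int_x^{+\infty}|U|^2dy$. Since $W$ is real, $\partial_tm_0=2|U|^2\partial_x\Theta_0$ for $x\le3$.

Let $\zeta$ be smooth and non-increasing, with $\zeta=1$ on $[0,1]$ and $\zeta=0$ on $[2,3]$. For $0<x\le3$, set
\[
m=\zeta(x)(C_0-x^n)+(1-\zeta(x))m_0,\qquad\varrho=-\partial_xm.
\]
If $C_0$ is large, then $\varrho>0$. Define $\Theta$ by $2\varrho\,\partial_x\Theta=\partial_tm$ and $\Theta(3,t)=\Theta_0(3,t)$. Then $\partial_t\varrho+2\partial_x(\varrho\,\partial_x\Theta)=0$. Therefore $\widetilde U=\sqrt\varrho\,e^{i\Theta}$ solves the one-dimensional equation with the real potential
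\[
\widetilde W=\partial_t\Theta+(\partial_x\Theta)^2-\varrho^{-\frac12}\partial_x^2\varrho^{\frac12}.
\]
The pairs $(\widetilde U,\widetilde W)$ and $(U,W)$ agree for $2\le x\le3$, and we extend the first by the second for $x>3$. Finally, for $x$ in $\Rn$, set
\[
u(x,t)=|x|^{-\frac{n-1}2}\,\widetilde U(|x|,t),\qquad V(x,t)=\widetilde W(|x|,t)+\frac{(n-1)(n-3)}{4|x|^2}\,.
\]
In the unit ball, $u=\sqrt n\,e^{i\Theta(1,t)}$ and $V=\partial_t\Theta(1,t)$, so there is no singularity at the origin. Thus $u$ is a nonzero solution of class $\mathcal C^{\nu-3}$, and $V$ is real and of class $\mathcal C^{\nu-5}\subset C^p$. The bounds \eqref{Vbounds} and the assertions on $H^p$ and $\jx^pu$ follow from \eqref{sizes}. The supports of $u(\pm1)$ are compact by \eqref{vanish}, and $M_\infty(V)\le C\sqrt p$ by \eqref{Wlim}.
\end{proof}

\begin{remark}
The inequality $T/\alpha\beta>1/4$ must remain strict in Theorems \ref{T1} and \ref{T3}, since the end-point examples of \cite[Theorem 2]{EKPV10} and \cite{FS} satisfy all the other hypotheses. We do not know the best value of $\e_0$, nor the best coefficient of $T^2M_\infty(V)^2$ in \eqref{threshold}.
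\end{remark}

\end{document}
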